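\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[round]{natbib}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathcal T}}
\def\ebf{{\mathbf e}}
\def\zero{{\mathbf 0}}
\def\Pt{P_\tau}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\ind}{{\bf 1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The 0--1 law for first-passage percolation holds in the plane and fails in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ahlberg proved that a first-passage infection on an essentially 1-dimensional periodic graph has a trivial tail $\sigma$-algebra, and asked what happens on $\Z^d$. We show that the answer depends on the dimension. On $\Z^2$ the 0--1 law holds under mild conditions, and infections started from any two finite sets can be coupled so that they eventually agree. For $d\ge4$ the law fails for every passage-time distribution with a log-concave density of bounded support, such as the uniform distribution. In these dimensions the source can be estimated from a single snapshot of the infected set, with a mean square error that stays bounded for all time.

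The high-dimensional results follow from an inequality valid in every dimension. Travel times to a hyperplane, tilted by slopes $\rho$ and $\sigma$, have covariance at most $C|\rho-\sigma|^{-2}$, however distant the hyperplane is. Nothing is assumed about the asymptotic shape. The proof embeds the lattice translations in a continuous flow, and uses an exact identity obtained by sliding Poisson points along a geodesic. The case $d=3$ is borderline for the inequality and remains open.

\medskip\noindent{\bf Keywords.} First-passage percolation, 0--1 law, exact coupling, source detection.

\noindent{\bf MSC 2020.} 60K35, 60F20, 60G55.
\end{abstract}

\section{Introduction}

First-passage percolation describes an infection that spreads along the edges of a graph with random delays. On the $\Z^d$ lattice the infected region grows linearly and approaches a deterministic shape \citep{coxdur81}, so to first order the infection forgets how it began. This paper asks whether it forgets completely. Does an observer who sees the infected region exactly, but only at a very late time, learn anything about its early history?

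\cite{ahlberg} showed that on essentially 1-dimensional periodic graphs the observer learns nothing. Any two infections can be coupled to agree eventually, and every tail event has probability 0 or 1. He also showed that this 0--1 law fails on the binary tree, and singled out $\Z^d$ as the case to be settled. One might expect the lattice, with its polynomial growth, to behave like the 1-dimensional graphs. We prove that it does when $d=2$, and that it behaves like the tree when $d\ge4$.

\paragraph{Description of model}

The edges of $\Z^d$, $d\ge2$, carry i.i.d.\ non-negative \emph{passage times} $\tau_e$ with distribution $\Pt$. We write $m_\tau$ and $M_\tau$ for the infimum and supremum of its support. The \emph{travel time} $T(I,y)$ is the infimum of $\sum_{e\in\Gamma}\tau_e$ over paths $\Gamma$ from the set $I$ to the vertex $y$. For a finite nonempty set $I$ of initially infected vertices, put
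$$
B_t:=\{y\in\Z^d:T(I,y)\le t\},\qquad \T:=\bigcap_{t\ge0}\sigma(B_s:s\ge t).
$$
We regard tail events as sets of trajectories, so that they make sense for every $I$. The \emph{0--1 law} is the statement that $\T$ is trivial. A coupling of two infections is \emph{exact} if almost surely $B_t=B'_t$ for all large $t$.

We use two conditions, in which $p_c$ and $\vec p_c$ are the critical probabilities of ordinary and oriented bond percolation.
\begin{enumerate}[\quad (A)]
\item $\Pt$ dominates a positive multiple of Lebesgue measure on some interval. Moreover, $\Pt(\{m_\tau\})<p_c$ if $m_\tau=0$, and $\Pt(\{m_\tau\})<\vec p_c$ if $m_\tau>0$.
\item $\Pt$ has no atoms, $M_\tau<\infty$, and $y\mapsto P(\tau_e>y)$ is log-concave.
\end{enumerate}
The second part of (A) says that $\Pt$ is \emph{useful} in the sense of \cite{vdbk93}. Condition (B) implies (A). It is satisfied by every log-concave density with bounded support, and in particular by the uniform distribution on an interval.

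\paragraph{Background}

The 0--1 law concerns effects of order one in travel times over arbitrarily long distances, which is far below the precision of the available fluctuation bounds. On $\Z^d$ the variance at distance $n$ is known to be $O(n/\log n)$ \citep{bks03,dhs15}. For rotationally invariant models this was recently improved to $O(n^{1-\epsilon})$ by \cite{bss26} and \cite{abr26}.

In the plane, preliminary preprints from December 2026 report variance bounds of order $n^{2/3}$ and convergence to the directed landscape for certain models. These are the drafts discussed by \cite{spece26}, and the work of Armstrong and of Bou-Rabee, Yang and Zhang described in arXiv:2612.24334. We know them only through those accounts and do not use them. Diffusive bounds for increments of travel times occur in that line of work (see also arXiv:2612.38671), and were earlier pursued by \cite{alekri21} and \cite{batshe26}. Our auxiliary Lemma~\ref{lma:conc} is a bound of this kind, and we claim no priority for it.

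Locating the source of a growth process from a snapshot has been studied mainly on trees, where \cite{bdl17} and \cite{khiloh15} found confidence sets of bounded size. \cite{gkp26} consider the corresponding problem for the trace of a random walk.

\paragraph{The 0--1 law on the lattice}

In the plane the infection forgets everything.

\begin{thm}[0--1 law in the plane]\label{thm:plane}
Let $d=2$ and assume (A). Every event in $\T$ has probability 0 or 1, and this probability does not depend on $I$. Infections started from any two finite nonempty sets admit an exact coupling.
\end{thm}

Some restriction on the atom at $m_\tau$ is necessary; see Section~\ref{sec:flat}. Our main results show that in four and more dimensions the conclusion fails even for the most regular distributions.

\begin{thm}[Failure of the 0--1 law]\label{thm:fail}
Let $d\ge4$ and assume (B). For every finite nonempty $I$ there is a real-valued $\T$-measurable random variable with an absolutely continuous distribution. In particular, $\T$ contains events of every probability in $[0,1]$.
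\end{thm}

\begin{thm}[Recovery of the source]\label{thm:source}
Let $d\ge4$ and assume (B). There is a map $\xi$ from the finite nonempty subsets of $\Z^d$ to $\R^d$, satisfying $\xi(A+x)=\xi(A)+x$ for $x\in\Z^d$, and a constant $C<\infty$, such that for an infection started from any single vertex $x$,
$$
\E\big[|\xi(B_t)-x|^2\big]\le C\qquad\text{for all }t\ge0.
$$
Infections started from two different vertices admit no exact coupling.
\end{thm}

Thus, among the order $t^d$ infected vertices, one can point to a set of size $O(\epsilon^{-d/2})$ that contains the source with probability at least $1-\epsilon$. There is no need to know $t$.

\paragraph{Decorrelation between directions}

Whenever (B) is assumed we rescale time so that $M_\tau=1$. There is then an $r\in(0,1/2]$ such that
\begin{equation}\label{eq:r}
P\Big(\min_{\|y\|_1=n}T(\zero,y)\le 2rn\Big)\le e^{-n}\qquad\text{for all }n\ge1.
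\end{equation}
To see this, choose $\lambda\ge1$ with $2d\E[e^{-\lambda\tau_e}]\le e^{-2}$, set $2r=1/\lambda$, and apply the exponential Markov inequality to each self-avoiding path of length $n$. Let $Q:=[-r,r]^{d-1}\times\{0\}$ and $H_R:=\{y\in\Z^d:y_d=R\}$. For $\rho\in Q$ define the \emph{tilted travel time}
$$
T_{\rho,R}(I):=\inf_{y\in H_R}\big[T(I,y)-\rho\cdot y\big],\qquad T_{\rho,R}:=T_{\rho,R}(\{\zero\}).
$$
By \eqref{eq:r}, the infimum is almost surely attained, and $\sup_{\rho\in Q}|T_{\rho,R}|$ is at most $|R|$ plus a random variable with an exponential tail. The tilt determines the direction in which the optimal path sets off.

\begin{thm}[Covariance inequality]\label{thm:cov}
There is an absolute constant $C$ such that, for every $d\ge2$ and every $\Pt$ satisfying (B) with $M_\tau=1$,
$$
0\,\le\,\Cov(T_{\rho,R},T_{\sigma,R})\,\le\,\frac{C}{\|\rho-\sigma\|_\infty^2}\qquad\text{for all }R\ge1\text{ and distinct }\rho,\sigma\in Q.
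$$
\end{thm}

The exponent 2 is that of the covariance of the Airy process \citep{widom04}, so we expect it to be optimal when $d=2$. The bound is integrable over $Q\times Q$ precisely when $d\ge4$. Hence, for $d\ge4$ and bounded measurable $f$,
\begin{equation}\label{eq:bounded}
\sup_{R\ge1}\,\Var\Big(\int_Qf(\rho)\,T_{\rho,R}\,d\rho\Big)<\infty.
\end{equation}
After averaging over directions, the noise accumulated over any distance is therefore of the same order as the effect of the first few edges. This is the reason for Theorems~\ref{thm:fail} and~\ref{thm:source}.

\begin{remark}
\emph{a)} We do not settle the case $d=3$. There Theorem~\ref{thm:cov}, combined with the trivial bound $O(R^2)$ on the covariance, shows only that the variance in \eqref{eq:bounded} is $O(\log R)$. Heuristically, a fluctuation exponent $\chi$ makes the scale $R$ contribute $R^{3\chi-1}$ to this variance. Since $\chi<1/3$ is predicted for $d=3$, we expect the 0--1 law to fail there too.
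\emph{b)} The proof of Theorem~\ref{thm:cov} needs bounded passage times. Exponential passage times are covered by Theorem~\ref{thm:plane} only.
\end{remark}

\paragraph{Outline of paper}

In Section~\ref{sec:timetable} we realise the infection in a random timetable, in which a translation in space is equivalent to a delay in time. Section~\ref{sec:slide} contains an exact formula for the effect of such a delay. Theorem~\ref{thm:cov} is deduced in Section~\ref{sec:cov}, and Theorems~\ref{thm:fail} and~\ref{thm:source} in Section~\ref{sec:memory}. Condition (B) is in force throughout these sections. Section~\ref{sec:plane} treats the plane and can be read on its own.

\section{A periodic timetable}\label{sec:timetable}

We wish to move one travel time away from another by a translation, and to follow their covariance continuously. Lattice translations are discrete. We therefore let passage times depend on the moment of use, and move in time instead.

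\subsection{A single edge}\label{sec:edge}

The function $\Psi(y):=-\log P(\tau_e>y)$ is convex on $(-\infty,1)$ and vanishes for $y\le0$. Its second derivative is a measure $\nu$ on $[0,1)$, finite on compact subsets, and
$$
\Psi(y)=\int(y-\ell)_+\,\nu(d\ell)\qquad\text{for }y<1.
$$
Suppose that an edge is served by trains whose departure times $t$ and durations $\ell$ form a Poisson process of intensity $dt\,\nu(d\ell)$. Suppose also that the edge can be crossed on foot in one unit of time. Let $\phi(t)$ be the earliest arrival time of a traveller who is ready to leave at time $t$. The minimum is attained, since only finitely many trains run within any interval of length less than one.

The function $\phi$ is non-decreasing, and $\phi(t)$ depends only on the trains departing in $[t,t+1]$. For $0\le y<1$ we have $\phi(t)>t+y$ exactly when no train runs within $[t,t+y]$, which has probability $e^{-\Psi(y)}$. Thus $\phi(t)-t$ has distribution $\Pt$.

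\subsection{The lattice}

Fix $R\ge1$ and $\ebf\in\{\pm\ebf_1,\ldots,\pm\ebf_{d-1}\}$. Elements of $\Z^d\times\R$ are called \emph{points}, and we set
$$
\Theta(x,t):=(x+\ebf,\,t+3).
$$

\begin{df}
A \emph{train} is a triple $(e,t,\ell)$ consisting of an oriented edge, a departure time $t\in\R$ and a duration $\ell\in[0,1)$. Put $\Theta(e,t,\ell):=(e+\ebf,t+3,\ell)$. A \emph{service} is a $\Theta$-orbit of trains, and a \emph{timetable} is a countable set of services. An \emph{itinerary} in a timetable is a finite, possibly empty, sequence of consecutive moves of the following kinds:
\begin{enumerate}[\quad a)]
\item a \emph{wait} from $(x,t)$ to $(x,t')$, where $t'>t$;
\item a \emph{walk} from $(x,t)$ to $(y,t+1)$, where $y$ is a neighbour of $x$;
\item a \emph{ride} from $(x,t)$ to $(y,t+\ell)$, where $((x,y),t,\ell)$ is a train of the timetable.
\end{enumerate}
We write $p\preceq q$ if some itinerary leads from $p$ to $q$.
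\end{df}

Choose one oriented edge from each orbit under translation by $\ebf$, and represent a service by its train on such an edge. From now on $\omega$ is the Poisson timetable with intensity $dt\,\nu(d\ell)$ on each representative edge. The function $\phi$ associated with the oriented edge $e$ is denoted by $\phi_e$.

Although $\omega$ is periodic, a single infection never notices this.

\begin{lma}\label{lma:law}
Fix $s\in\R$ and let $h(y):=\inf\{t:(\zero,s)\preceq(y,t)\}$. The variables
$$
w_e:=\phi_e(h(x))-h(x),\qquad e=(x,y),
$$
are i.i.d.\ with distribution $\Pt$, and $h-s$ is the travel time from $\zero$ for these oriented weights. Moreover, $\{h(y)-s\}_{y\in\Z^d}$ has the same distribution as $\{T(\zero,y)\}_{y\in\Z^d}$.
\end{lma}

\begin{proof}
Since $\phi_e$ is non-decreasing and $\phi_e(t)\ge t$, Dijkstra's algorithm computes $h$. It settles the vertices in order of arrival. When $x$ is settled, it reads $w_e$ for the edges $e$ leaving $x$. If $e=e_0+k\ebf$ with $e_0$ a representative, this requires only the trains on $e_0$ that depart in the window
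$$
[h(x)-3k,\;h(x)-3k+1].
$$
Walking shows that
\begin{equation}\label{eq:lip}
|h(x+j\ebf)-h(x)|\le|j|\qquad\text{for all }j\in\Z.
\end{equation}
The windows of two different translates of $e_0$ therefore start at least two units apart, and are disjoint.

So each step reads a part of the Poisson process that is determined by, and disjoint from, the parts read before. By Section~\ref{sec:edge}, the values read are i.i.d.\ with distribution $\Pt$. The run has the same law as Dijkstra's algorithm for i.i.d.\ oriented weights, and in particular it settles every vertex. For the last statement, give each unoriented edge the weight of the orientation that is read first. The other orientation plays no part in the computation of $h$.
\end{proof}

For $\rho\in Q$ let $\alpha_\rho:=(3-\rho\cdot\ebf)^{-1}\in[1/4,1/2]$. The \emph{$\rho$-cost} of a point $(y,t)$ with $y\in H_R$ is $\alpha_\rho(t-\rho\cdot y)$, and we define
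$$
N_\rho(q):=\inf\big\{\alpha_\rho(t-\rho\cdot y):q\preceq(y,t),\ y\in H_R\big\}.
$$
We abbreviate $N_\rho(\zero,s)$ to $N_\rho(s)$. In every timetable $N_\rho$ is non-decreasing with respect to $\preceq$. Since $H_R+\ebf=H_R$ and $(x,t+2)\preceq\Theta(x,t)$, we also have
\begin{equation}\label{eq:N}
N_\rho(\Theta q)=N_\rho(q)+1,\qquad N_\rho(s)\le N_\rho(s')\le N_\rho(s)+1\quad\text{for }s\le s'\le s+2.
\end{equation}
By Lemma~\ref{lma:law}, for each fixed $s$,
\begin{equation}\label{eq:samelaw}
\{N_\rho(s)-\alpha_\rho s\}_{\rho\in Q}\;\stackrel{d}{=}\;\{\alpha_\rho T_{\rho,R}\}_{\rho\in Q}.
\end{equation}

\section{Sliding a geodesic}\label{sec:slide}

\subsection{The slide}

Fix $\rho\in Q$ and $s\in\R$, and let $h$ and $w_e$ be as in Lemma~\ref{lma:law}. Almost surely all $w_e$ lie in $(0,1)$, geodesics from $\zero$ exist and are unique, and $h(y)-\rho\cdot y$ has a unique minimiser in $H_R$. Also, almost surely no two trains leave from the same point or arrive at the same point. We work on the event that all of this holds.

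Let $\zero=x_0,x_1,\ldots,x_n$ be the geodesic to the minimiser, and put
$$
e_j:=(x_{j-1},x_j),\qquad t_j:=h(x_j),\qquad P_j:=(x_j,t_j).
$$
Then $t_0=s$ and $0<t_j-t_{j-1}<1$. The edge $e_j$ is crossed by a unique train $(e_j,t_j-\ell_j,\ell_j)$, which departs no earlier than $t_{j-1}$. By uniqueness of geodesics, an itinerary from $P_0$ can arrive at $P_j$, $j\ge1$, only by riding this train.

On each edge the optimal traveller first waits and then rides. The slide reverses this order, in a manner reminiscent of Sch\"utzenberger's jeu de taquin.

\begin{df}
The timetable $S_{\rho,s}\omega$ is obtained from $\omega$ by replacing the service of $(e_j,t_j-\ell_j,\ell_j)$ with the service of $(e_j,t_{j-1},\ell_j)$, for $j=1,\ldots,n$. In either timetable, the image under $\Theta^k$ of the $j$th of these trains is called the \emph{moved train} $(j,k)$.
\end{df}

The $n$ services are distinct, both before and after the slide, since they lie in the disjoint windows of Lemma~\ref{lma:law}. In both timetables $P_0\preceq P_1\preceq\cdots\preceq P_n$.

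Call a point $(y,t)$ \emph{late} if $t\ge h(y)$ and it is not one of $P_0,\ldots,P_n$. Here $h$ always refers to the original timetable. After the slide, a late traveller never catches up.

\begin{lma}\label{lma:late}
In $S_{\rho,s}\omega$, every move from a late point leads to a late point.
\end{lma}

\begin{proof}
A late point can be reached from $P_0$ in $\omega$, and its time exceeds $s$. A wait, a walk, or a ride on an unmoved train is also a move in $\omega$. It therefore leads to a point $(y,t)$ with $t\ge h(y)$ and $t>s$, and this point cannot be any $P_j$.

The moved train $(j,k)$ departs from $\Theta^kP_{j-1}$. For $k=0$ this point is not late. For $k<0$ it is not late either, since \eqref{eq:lip} gives $t_{j-1}+3k<h(x_{j-1}+k\ebf)$. For $k>0$ the train arrives at $x_j+k\ebf$ no earlier than
$$
t_{j-1}+3k\;>\;t_j+k\;\ge\;h(x_j+k\ebf),
$$
and hence at a late point.
\end{proof}

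\subsection{An exact identity}

The next proposition says that biasing the timetable by an increment of $N_\rho$ has the same effect as performing a slide at a uniformly chosen time.

\begin{prop}\label{prop:identity}
For $\rho\in Q$, $u<v$, and measurable $\Phi\ge0$,
$$
\E\big[\Phi(\omega)\,\big(N_\rho(v)-N_\rho(u)\big)\big]\;=\;\alpha_\rho\int_u^v\E\big[\Phi(S_{\rho,s}\omega)\big]\,ds.
$$
\end{prop}

\begin{proof}
We use the multivariate Mecke formula \citep[Theorem 4.4]{laspen18}. For a Poisson process $\omega$ with $\sigma$-finite intensity $\mu$ and measurable $f\ge0$, it states that
$$
\E\sum f(\zeta_1,\ldots,\zeta_n,\omega)=\int\E\big[f(\zeta_1,\ldots,\zeta_n,\omega\cup\{\zeta_1,\ldots,\zeta_n\})\big]\,d\mu^{n},
$$
where the sum is over $n$-tuples of distinct elements of $\omega$.

A \emph{plan} $\pi$ consists of a self-avoiding path $x_0,\ldots,x_n$ from $\zero$ to $H_R$, real numbers $t_0,\ldots,t_n$, and durations $\ell_1,\ldots,\ell_n$. Let $d\pi$ be counting measure on paths times $dt_0\cdots dt_n\,\nu(d\ell_1)\cdots\nu(d\ell_n)$. Write $\pi^+$ for the set of services of the trains $(e_j,t_j-\ell_j,\ell_j)$, and $\pi^-$ for that of the trains $(e_j,t_{j-1},\ell_j)$. Put $z(\pi):=t_n-\rho\cdot x_n$. Call $\pi$ \emph{optimal} in a timetable if the almost sure properties above hold there for $s=t_0$, and the construction produces $\pi$. Applying the Mecke formula for each fixed $t_0$ gives
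\begin{equation}\label{eq:mecke}
\int_u^v\E\big[\Phi(S_{\rho,s}\omega)\big]\,ds=\int_{\{u<t_0<v\}}\E\big[\Phi(\omega\cup\pi^-)\ind_{\{\pi\text{ optimal in }\omega\cup\pi^+\}}\big]\,d\pi.
\end{equation}

Given a timetable and $z\in\R$, let $L_z(x)$ be the supremum of the times $t$ such that $(x,t)\preceq(y,t')$ for some $y\in H_R$ and $t'\le z+\rho\cdot y$. Call $\pi$ \emph{tight} in the timetable if, with $z=z(\pi)$,
\begin{enumerate}[\quad (i)]
\item $\pi^-$ consists of $n$ distinct services of the timetable;
\item $L_z(x_j)=t_j$ for $j=0,\ldots,n$;
\item $n$ is the first index $j$ such that $x_j\in H_R$ and $t_j-\rho\cdot x_j=z$.
\end{enumerate}

A plan that is optimal in $\omega\cup\pi^+$ is tight in $\omega\cup\pi^-$. Property (i) was noted above, and (iii) follows from uniqueness of the minimiser. For (ii), the relation $P_j\preceq P_n$ gives $L_z(x_j)\ge t_j$. If $t>t_j$, then $(x_j,t)$ is late, so by Lemma~\ref{lma:late} only late points can be reached from it. Every late point $(y,t')$ with $y\in H_R$ has $t'-\rho\cdot y>z$, and hence $L_z(x_j)\le t_j$.

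We therefore get an upper bound for \eqref{eq:mecke} by replacing the event in the indicator with $\{\pi\text{ tight in }\omega\cup\pi^-\}$. Substitute $z=t_n-\rho\cdot x_n$ for $t_n$. The remaining variables $(t_{j-1},\ell_j)$, $1\le j\le n$, parametrise the services of $\pi^-$, so the Mecke formula can be applied in reverse for each fixed $z$. The upper bound equals
$$
\int_\R\E\Big[\Phi(\omega)\cdot\#\{\pi\text{ tight in }\omega:z(\pi)=z,\ u<t_0<v\}\Big]\,dz.
$$

Almost surely there is at most one tight plan for each $z$. Indeed, $x_0=\zero$, the vertex $x_j$ determines $t_j$ by (ii), the unique train leaving $(x_j,t_j)$ determines $x_{j+1}$ and $\ell_{j+1}$, and (iii) determines when to stop. If such a plan has $u<t_0<v$, then $u<L_z(\zero)<v$, which implies $N_\rho(u)\le\alpha_\rho z\le N_\rho(v)$. We have shown that
$$
\alpha_\rho\int_u^v\E\big[\Phi(S_{\rho,s}\omega)\big]\,ds\;\le\;\E\big[\Phi(\omega)\big(N_\rho(v)-N_\rho(u)\big)\big].
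$$
This is an inequality between two measures on timetables. By \eqref{eq:samelaw} both have total mass $\alpha_\rho(v-u)$, so they are equal.
\end{proof}

\subsection{The effect on travel times}

A slide moves at least $R$ services. Its effect on the quantities we need is nevertheless bounded uniformly in $R$.

\begin{lma}\label{lma:stable}
Let $p=(\zero,s)$, and let a prime denote evaluation in $S_{\rho,s}\omega$. For every $\sigma\in Q$ and every point $q$:
\begin{enumerate}[\quad a)]
\item $N_\sigma(p)-1\le N'_\sigma(p)\le N_\sigma(p)$.
\item $|N'_\rho(q)-N_\rho(q)|\le2$.
\item Put $D:=[N_\rho(p)-N_\rho(q)]-[N_\sigma(p)-N_\sigma(q)]$. If $N'_\sigma(q)\ne N_\sigma(q)$, then $D\ge-3$ and $D'\ge-3$.
\end{enumerate}
\end{lma}

\begin{proof}
\emph{a)} The point $(\zero,s+1)$ is late, and all late points can be reached from $p$ in $\omega$. Lemma~\ref{lma:late} and \eqref{eq:N} give
$$
N_\sigma(p)\le N'_\sigma(s+1)\le N'_\sigma(p)+1.
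$$
Next, consider an itinerary from $p$ in $\omega$. If it uses no moved train, it remains valid after the slide. Otherwise its last moved train arrives at some $\Theta^kP_j$, and $k\ge0$ by \eqref{eq:lip}. After the slide we still have $p\preceq P_j\preceq\Theta^kP_j$, and the rest of the itinerary remains valid. Thus $N'_\sigma(p)\le N_\sigma(p)$.

\emph{b)} and \emph{c)} Suppose that $N'_\sigma(q)\ne N_\sigma(q)$. In the timetable with the smaller value, take an itinerary from $q$ to $H_R$ whose endpoint has $\sigma$-cost $c$ less than the larger value. It must use a moved train. Let $(j,k)$ be the first one. This train is boarded at $x_{j-1}+k\ebf$, at a time in $[t_{j-1}+3k,\,t_{j-1}+3k+1]$.

Up to the boarding point the itinerary is valid in both timetables. So in both of them $q\preceq\Theta^{k+1}P_{j-1}\preceq\Theta^{k+1}P_n$, and
$$
\max\{N_\rho(q),N'_\rho(q)\}\le N_\rho(p)+k+1.
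$$
On the other hand, the boarding point can be reached from $\Theta^kp$ by way of $\Theta^kP_{j-1}$. Using \emph{a)}, we get
$$
c\;\ge\;\min\{N_\sigma(p),N'_\sigma(p)\}+k\;\ge\;N_\sigma(p)+k-1.
$$
Eliminating $k$ and taking the infimum over $c$ gives
$$
\max\{N_\rho(q),N'_\rho(q)\}-N_\rho(p)\;\le\;\min\{N_\sigma(q),N'_\sigma(q)\}-N_\sigma(p)+2.
$$
For $\sigma=\rho$ this proves \emph{b)}. For general $\sigma$ it gives $D\ge-2$ and, together with \emph{a)}, $D'\ge-3$.
\end{proof}

\section{Decorrelation between directions}\label{sec:cov}

Proposition~\ref{prop:identity} and Lemma~\ref{lma:stable} show that the increments of $N_\rho$ have a bounded size-bias coupling. Such a coupling implies concentration, as observed by \cite{ghogol11}.

\begin{lma}\label{lma:conc}
For $\rho\in Q$, integers $n\ge0$, and $|\lambda|\le1/4$,
$$
\E\big[e^{\lambda(N_\rho(n)-N_\rho(0)-\alpha_\rho n)}\big]\le e^{2n\lambda^2}.
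$$
\end{lma}

\begin{proof}
The variable $Y:=N_\rho(n)-N_\rho(0)$ is bounded by \eqref{eq:N}. Let $M(\lambda):=\E[e^{\lambda Y}]$. Proposition~\ref{prop:identity} with $\Phi=e^{\lambda Y}$ gives
$$
M'(\lambda)=\alpha_\rho\int_0^n\E\big[e^{\lambda Y\circ S_{\rho,s}}\big]\,ds.
$$
By Lemma~\ref{lma:stable} \emph{b)} we have $|Y\circ S_{\rho,s}-Y|\le4$. Hence
$$
\Big|\frac{M'(\lambda)}{M(\lambda)}-\alpha_\rho n\Big|\le\alpha_\rho n\big(e^{4|\lambda|}-1\big)\le4n|\lambda|,
$$
and integration from $0$ to $\lambda$ completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:cov}}]
Tilted travel times are increasing in the passage times, so the lower bound is Harris' inequality. For the upper bound, build the timetable with $\ebf$ chosen so that $(\sigma-\rho)\cdot\ebf=\|\sigma-\rho\|_\infty$. Then $\delta:=\alpha_\sigma-\alpha_\rho$ satisfies
$$
\|\sigma-\rho\|_\infty/16\;\le\;\delta\;\le\;1/4.
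$$
For $s\ge0$ define
$$
D_s:=[N_\rho(s)-N_\rho(0)]-[N_\sigma(s)-N_\sigma(0)],
$$
which has mean $-\delta s$. Lemma~\ref{lma:conc} and the Cauchy--Schwarz inequality give $\E[e^{\lambda D_n}]\le e^{-\lambda\delta n+8n\lambda^2}$ for $0\le\lambda\le1/8$. With $\lambda=\delta/16$ we obtain
\begin{equation}\label{eq:pn}
p_n:=P(D_n>-9)\le2e^{-\delta^2n/32}.
\end{equation}

We will show that, up to a telescoping term, $\Cov(N_\sigma(0),N_\rho(n))$ decreases by at most $7p_n$ when $n$ increases by one. Lemma~\ref{lma:stable} does not bound the change in $N_\sigma(0)$ under a $\rho$-slide. We therefore split $N_\sigma(0)$ into two parts, and use a different slide for each:
$$
X_n:=(D_n+4)_+,\qquad G_n:=N_\sigma(0)-X_n.
$$
In the following two claims $s\in[n,n+1]$, so that $|D_s-D_n|\le1$ both before and after a slide, by \eqref{eq:N}. Lemma~\ref{lma:stable} is applied with $q=(\zero,0)$.

\begin{claim}\label{cl:1}
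$\quad|G_n\circ S_{\rho,s}-G_n|\le5\cdot\ind_{\{D_n>-9\}}$.
\end{claim}

We have $N_\sigma(0)-D_s=N_\rho(0)+[N_\sigma(s)-N_\rho(s)]$. By parts \emph{a)} and \emph{b)} of the lemma, the slide changes this by at most 3. It therefore changes $N_\sigma(0)-D_n$ by at most 5.

If the slide changes $N_\sigma(0)$, then part \emph{c)} shows that $D_n\ge-4$ both before and after it. In this case $G_n=N_\sigma(0)-D_n-4$ in both timetables, and the claim follows. If the slide does not change $N_\sigma(0)$, then it changes $D_n$ by at most 5. It then changes $X_n$ by at most 5, and not at all when $D_n\le-9$.

\begin{claim}\label{cl:2}
$\quad X_n\circ S_{\sigma,s}-X_n\ge-8\cdot\ind_{\{D_n>-9\}}$.
\end{claim}

This is clear when $X_n=0$, so assume that $D_n>-4$. Exchanging the roles of $\rho$ and $\sigma$ replaces $D_s$ by $-D_s$. If $S_{\sigma,s}$ changes $N_\rho(0)$, then part \emph{c)} gives $D_s\le3$, so that $X_n\le8$. Otherwise it changes $D_n$ by at most 5, as above. The claim follows in both cases.

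\medskip
Put $\Delta_n^\rho:=N_\rho(n+1)-N_\rho(n)\in[0,1]$, and define $\Delta_n^\sigma$ in the same way. For integrable $\Phi$, Proposition~\ref{prop:identity} reads
$$
\Cov(\Phi,\Delta_n^\rho)=\alpha_\rho\int_n^{n+1}\E[\Phi\circ S_{\rho,s}-\Phi]\,ds,
$$
and likewise for $\sigma$. Since $\Delta_n^\rho-\Delta_n^\sigma=D_{n+1}-D_n$,
$$
\Cov\big(N_\sigma(0),\Delta_n^\rho\big)=\Cov(G_n,\Delta_n^\rho)+\Cov(X_n,\Delta_n^\sigma)+\Cov(X_n,D_{n+1}-D_n).
$$
By Claims~\ref{cl:1} and~\ref{cl:2}, the first two terms are at least $-\frac52p_n$ and $-4p_n$. In the third, $X_n\ge0$, while $D_{n+1}-D_n$ has negative mean and absolute value at most one. Taylor's formula for $x\mapsto\frac12(x+4)_+^2$ therefore gives
$$
\Cov(X_n,D_{n+1}-D_n)\ge\E\big[X_n(D_{n+1}-D_n)\big]\ge\tfrac12\E\big[X_{n+1}^2-X_n^2\big]-\tfrac12p_n.
$$
Summing over $0\le n<m$ and using $X_0=4$, we find that
$$
\Cov\big(N_\sigma(0),N_\rho(0)\big)\le\Cov\big(N_\sigma(0),N_\rho(m)\big)+8+7\sum_{n\ge0}p_n.
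$$
The variable $N_\rho(m)-\alpha_\rho m$ is $N_\rho(0)$ evaluated in the timetable shifted by time $m$. The Poisson process is mixing under time shifts and the variables are square integrable, so the covariance on the right tends to zero as $m\to\infty$. By \eqref{eq:pn} the remaining terms are $O(\delta^{-2})$, with an absolute constant. The theorem now follows from \eqref{eq:samelaw}.
\end{proof}

\section{Memory in dimension four and higher}\label{sec:memory}

We return to ordinary first-passage percolation, and assume that $d\ge4$. Since passage times are bounded by one, every finite nonempty set $A$ satisfies
\begin{equation}\label{eq:seed}
|T_{\rho,R}(A)-T_{\rho,R}|\le\max_{x\in A}\|x\|_1.
\end{equation}

\subsection{A non-constant tail variable}

\begin{proof}[{\bf Proof of Theorem \ref{thm:fail}}]
Let $V_R$ be the average of $T_{\rho,R}(I)$ over $\rho\in Q$. By \eqref{eq:bounded} and \eqref{eq:seed}, the sequence $V_R-\E[V_R]$ is bounded in $L^2$. By weak compactness and Mazur's lemma, there are finite convex combinations $W_k$ of $\{V_R-\E[V_R]\}_{R\ge k}$ that converge in $L^2$. After passing to a subsequence, they also converge almost surely. Let $W:=\limsup_kW_k$, which is almost surely finite.

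The event that all the sets $B_t$ are finite belongs to $\T$, and has probability one by \eqref{eq:r}. Redefine $W$ to be zero outside it. On this event, for each $t$, the hyperplane $H_R$ misses $B_t$ for all large $R$. So $W$ is unchanged if $T(I,y)$ is replaced by $\max\{T(I,y),t\}$ in its definition. The latter variables are determined by $\{B_s\}_{s\ge t}$, and hence $W$ is $\T$-measurable.

Let $\partial I$ be the set of edges with exactly one endpoint in $I$. For $y\notin I$, the infimum defining $T(I,y)$ may be restricted to paths that use exactly one edge of $\partial I$. Adding $c$ to all passage times in $\partial I$ therefore adds $c$ to $V_R$ for all large $R$, and adds $c$ to $W$.

Now fix the passage times outside $\partial I$, and let $E\subset\R$ be a Borel set of Lebesgue measure zero. Every line in $\R^{\partial I}$ with direction $(1,\ldots,1)$ meets $\{W\in E\}$ in a null set. Under (B) the passage times in $\partial I$ have a joint density, so Fubini's theorem gives $P(W\in E)=0$.
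\end{proof}

\subsection{Locating the source}

\begin{proof}[{\bf Proof of Theorem \ref{thm:source}}]
By symmetry it suffices to construct the first coordinate of $\xi$. For finite nonempty $A$ and $R\in\Z$, put
$$
Y_R(A):=-\frac{\int_Q\rho_1\,T_{\rho,R}(A)\,d\rho}{\int_Q\rho_1^2\,d\rho},\qquad g_R(A):=\E[Y_R(A)].
$$
Reflection in the first coordinate shows that $g_R(\{\zero\})=0$. So $Y_R(\{\zero\})$, $R\ge1$, is bounded in $L^2$ by \eqref{eq:bounded}, and $g_R(A)$ is bounded in $R$ for each $A$ by \eqref{eq:seed}. Translation invariance gives
\begin{equation}\label{eq:equiv}
g_R(A+x)=g_{R-x_d}(A)+x_1.
\end{equation}
There are countably many sets $A$. A diagonal argument therefore provides $n_k\to\infty$ such that
$$
\xi_1(A):=\lim_{k\to\infty}\frac1{n_k}\sum_{R=1}^{n_k}g_R(A)
$$
exists for all of them. By \eqref{eq:equiv} we have $\xi_1(A+x)=\xi_1(A)+x_1$. We may thus assume that the source is $\zero$.

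Fix $t$ and $A$ with $P(B_t=A)>0$. For $y\notin A$, let $T^\circ(y)$ be the travel time to $y$ from the outer vertex boundary of $A$, using only edges with no endpoint in $A$. The function $T^\circ$ is independent of the event $\{B_t=A\}$, which is determined by the other edges. We always have $0\le T(A,y)-T^\circ(y)\le1$. On $\{B_t=A\}$ the outer boundary is infected during $(t,t+1]$, so there we also have $0\le T(\zero,y)-t-T^\circ(y)\le1$. Consequently, if $H_R\cap A=\emptyset$,
$$
\big|\E[T_{\rho,R}\,|\,B_t=A]-t-\E[T_{\rho,R}(A)]\big|\le1.
$$
Since $\int_Q\rho_1\,d\rho=0$, it follows that
$$
\big|\E[Y_R(\{\zero\})\,|\,B_t=A]-g_R(A)\big|\le C_1,
$$
where $C_1$ depends only on $r$. For any finite family $\mathcal A$ of such sets, and all large $R$, Jensen's inequality now gives
$$
\sum_{A\in\mathcal A}P(B_t=A)\,g_R(A)^2\le2\E\big[Y_R(\{\zero\})^2\big]+2C_1^2\le C_2,
$$
where $C_2$ does not depend on $t$, $R$ or $\mathcal A$. By convexity the same bound holds with $\xi_1$ in place of $g_R$. Letting $\mathcal A$ increase, we obtain $\E[\xi_1(B_t)^2]\le C_2$.

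Finally, suppose that infections started from $x$ and $x'$ are exactly coupled. Then $\xi(B_t)-\xi(B'_t)$ tends to zero almost surely and is bounded in $L^2$, so its mean tends to zero. By translation invariance this mean equals $x-x'$ for all $t$. Hence $x=x'$.
\end{proof}

\section{Exact coupling and a 0--1 law in the plane}\label{sec:plane}

Let $d=2$ and assume (A). We give the infection a competitor that starts from a larger set but is slightly slower. The slowdown is too weak to be detected, yet strong enough to use up the head start in every direction. Square-summable perturbations of this kind underlie the planar fluctuation bounds of \cite{newpiz95} and \cite{chatterjee19}.

\subsection{A slowed competitor}

Choose $0<a<b\le2a$ such that $\Pt$ is a mixture in which the uniform distribution on $[a,b]$ has positive weight. Generate the passage times accordingly, and call an edge \emph{marked} if it uses the uniform component. Fix a box $\Lambda\supset I$. An edge is \emph{inner} if both its endpoints lie in $\Lambda$, and \emph{outer} otherwise. Give the inner edges arbitrary fixed non-negative passage times, and put $F(x):=T(I,x)$.

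Let $|e|$ be the $\ell^1$-distance from $e$ to the origin. For $\eta\in(0,1)$ set
$$
\epsilon_e:=\frac{\eta}{(|e|+3)\log(|e|+3)},\qquad\psi(u):=\min\{u-a,\,b-u\}.
$$
Since $d=2$, we have $\sum_e\epsilon_e^2\le C\eta^2$. For an outer edge, let $\tau_e^*:=\tau_e+\epsilon_e\psi(\tau_e)$ if $e$ is marked, and $\tau^*_e:=\tau_e$ otherwise. Let $F^*$ be the travel time from $\Lambda$ for the weights $\tau^*$, and let $U:=\min\{F,F^*\}$.

We extend $F$, $F^*$ and $U$ to edges by taking the minimum over the two endpoints. For an outer edge define
\begin{equation}\label{eq:tilde}
\begin{split}
\tilde\tau_e\;&:=\;\min\{F(e)+\tau_e,\;F^*(e)+\tau_e^*\}-U(e)\\
&\phantom{:}=\;\tau_e+\min\{F(e)-U(e),\;\tau^*_e-\tau_e\}.
\end{split}
\end{equation}
Let $\tilde F$ be the travel time from $\Lambda$ for these weights. Since $\Pt(\{0\})<p_c$, almost surely only finitely many vertices are reached in finite time, and so geodesics exist. This remains true however the marked passage times are varied within $[a,b]$.

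\begin{lma}\label{lma:union}
We have $U=\tilde F$. If $\gamma$ is a $\tilde\tau$-geodesic from $\Lambda$ to $x$ consisting of outer edges, then
$$
0\le F(x)-U(x)\le\Big(\max_\Lambda F-\sum_{e\in\gamma}(\tau_e^*-\tau_e)\Big)_+.
$$
\end{lma}

\begin{proof}
The function $U$ vanishes on $\Lambda$, and $U(y)\le U(e)+\tilde\tau_e$ for both endpoints $y$ of an outer edge $e$. Thus $U\le\tilde F$. Also $\tilde F\le F^*$, since $\tilde\tau\le\tau^*$.

We prove $\tilde F\le F$ by induction along an $F$-geodesic. The inequality is trivial on $\Lambda$. Suppose that the geodesic crosses the outer edge $e$ from $x$ to $y$, and that $\tilde F(x)\le F(x)$, so that $\tilde F(x)=U(x)$. If $F^*(y)\le F(y)$, there is nothing to prove. Otherwise $U(y)=F(y)\ge U(x)$. Then $U(e)=U(x)$, and
$$
\tilde F(y)\le U(e)+\tilde\tau_e\le F(x)+\tau_e=F(y).
$$

If $\gamma$ crosses $e$ from $v$ to $w$, then $U(e)=U(v)$ and $U(w)=U(e)+\tilde\tau_e$. By \eqref{eq:tilde},
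$$
F(w)-U(w)\le F(e)-U(e)+\tau_e-\tilde\tau_e\le\big(F(v)-U(v)-(\tau_e^*-\tau_e)\big)_+.
$$
Iterating along $\gamma$ proves the second statement.
\end{proof}

\begin{lma}\label{lma:entropy}
On the outer edges, the joint law of the marks and $\tilde\tau$ has relative entropy at most $4\sum_e\epsilon_e^2$ with respect to the joint law of the marks and $\tau$.
\end{lma}

\begin{proof}
Condition on the marks and on the unmarked passage times, which are the same in both configurations. List the marked outer edges as $e_1,e_2,\ldots$ in increasing order of $U(e)$, breaking ties by a fixed ordering. Every marked outer edge appears in the list.

The edges $e_k,e_{k+1},\ldots$ are not reached before time $U(e_k)$, and take at least time $a$ to cross. Deleting them therefore does not change $\min\{F,U(e_k)+a\}$ or $\min\{F^*,U(e_k)+a\}$. It follows that $e_k$ and
$$
\kappa_k:=\min\{F(e_k)-U(e_k),\,a\}
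$$
are functions of $\tau_{e_1},\ldots,\tau_{e_{k-1}}$. Given these values, $\tau_{e_k}$ is uniform on $[a,b]$. Since $\psi\le a$, the variable $\tilde\tau_{e_k}$ is its image under
$$
u\mapsto u+\min\{\kappa_k,\epsilon_{e_k}\psi(u)\}.
$$
This is a bijection of $[a,b]$ with slopes between $1-\epsilon_{e_k}$ and $1+\epsilon_{e_k}$. By induction, $\tilde\tau_{e_1},\ldots,\tilde\tau_{e_{k-1}}$ carry the same information as $\tau_{e_1},\ldots,\tau_{e_{k-1}}$. Given them, the density of $\tilde\tau_{e_k}$ relative to the uniform distribution is within $2\epsilon_{e_k}$ of one, so its relative entropy is at most $4\epsilon_{e_k}^2$.

By the chain rule, the sequence $\{\tilde\tau_{e_k}\}_{k\ge1}$ has relative entropy at most $4\sum_e\epsilon_e^2$ with respect to an i.i.d.\ uniform sequence. The configuration is recovered from the sequence by placing each term on an edge determined by the earlier terms. Applied to an i.i.d.\ sequence, the same rule produces an i.i.d.\ configuration. The lemma follows.
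\end{proof}

To show that the competitor is overtaken, we use the case of a one-edge pattern in \citet[Theorem 1.4]{jacquet23}. It states that if $\Pt$ is useful and $J$ is a Borel set with $\Pt(J)>0$, then there are $c,C>0$ such that, for all $x$,
\begin{equation}\label{eq:pattern}
P\big(\text{some geodesic from $\zero$ to $x$ has fewer than $c\|x\|_1$ edges with $\tau_e\in J$}\big)\le Ce^{-c\|x\|_1}.
\end{equation}

\begin{lma}\label{lma:extinct}
Almost surely, $U(x)=F(x)$ for all but finitely many $x$.
\end{lma}

\begin{proof}
Choose a Borel subset $J$ of the middle third of $[a,b]$, with $\Pt(J)>0$, on which the conditional probability of a mark given the passage time is bounded away from zero. Call an edge \emph{good} if it is marked and its weight lies in $J$.

In an i.i.d.\ configuration, select a forest of geodesics from $\Lambda$ by Dijkstra's algorithm, without looking at the marks. Each of its paths is a geodesic between its own endpoints. Given the weights, the marks are independent. So \eqref{eq:pattern}, a Chernoff bound and the Borel--Cantelli lemma provide $c'>0$ such that, almost surely, for all but finitely many $y$ the selected path to $y$ has at least $c'\|y\|_1$ good edges. Finite relative entropy implies absolute continuity, so by Lemma~\ref{lma:entropy} the same holds for $\tilde\tau$.

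Apply this to the initial segments of the selected $\tilde\tau$-geodesic $\gamma_x$ to $x$. There is a finite $k_0$, not depending on $x$, such that for $k_0\le k\le c'\|x\|_1$ the $k$th good edge $e$ of $\gamma_x$ satisfies $|e|\le k/c'+1$. A good edge has $2\psi(\tau_e)\ge\psi(\tilde\tau_e)\ge(b-a)/3$, and hence $\tau_e^*-\tau_e\ge\epsilon_e(b-a)/6$. Since $\sum_k1/(k\log k)$ diverges,
$$
\sum_{e\in\gamma_x}(\tau_e^*-\tau_e)\to\infty\qquad\text{as }\|x\|_1\to\infty.
$$
Lemma~\ref{lma:union} completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:plane}}]
Let $E\in\T$, and write $P^I$ for probabilities when the initial set is $I$. By Lemmas~\ref{lma:union} and~\ref{lma:extinct}, almost surely $\{F\le t\}=\{\tilde F\le t\}$ for all large $t$. So $E$ occurs for one of these two processes exactly when it occurs for the other. Lemma~\ref{lma:entropy} and Pinsker's inequality give
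$$
\big|P^I(E\,|\,\tau_e:e\text{ inner})-P^\Lambda(E)\big|\le C\eta.
$$
As $\eta$ is arbitrary, the left-hand side vanishes. This holds for every box $\Lambda\supset I$, so $E$ is independent of every finite set of passage times. Hence $P^I(E)\in\{0,1\}$. Taking $\Lambda\supset I\cup I'$ shows that $P^I(E)=P^\Lambda(E)=P^{I'}(E)$.

Two processes with right-continuous paths in a Polish space admit an exact coupling if their laws agree on the tail $\sigma$-algebra \citep[Chapter 4, Section 9]{thorisson00}. This applies here, since $B_t$ is right-continuous with values in the countable space of finite subsets of $\Z^2$.
\end{proof}

\subsection{An absolutely continuous component is not enough}\label{sec:flat}

The 1-dimensional theorem of \cite{ahlberg} places no restriction on atoms. On the lattice a restriction is needed in every dimension $d\ge2$, because of the phenomenon found by \cite{durlig81}. Suppose that $m_\tau>0$ and $\vec p_c<\Pt(\{m_\tau\})<1$, and let $I=\{\zero\}$. The event
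$$
\Big\{\min_{\|x\|_1=n}T(\zero,x)=n\,m_\tau\text{ for all large }n\Big\}
$$
belongs to $\T$. It occurs if an infinite oriented path of edges with passage time $m_\tau$ starts at the origin. It fails if all edges at the origin have passage times larger than $m_\tau$. Its probability thus lies strictly between 0 and 1, however the remaining mass of $\Pt$ is distributed.

\end{document}
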